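\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pp}{\boldsymbol{p}}
\newcommand{\Ah}{\widehat{\mathcal{A}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\newcommand{\Li}{\text{\rm\pounds}}
\DeclareMathOperator{\ad}{ad}

\title[The $\pp$-adic duality and double shuffle]{The $\pp$-adic duality and the finite double shuffle relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M32.}
\keywords{Finite multiple zeta values, finite multiple polylogarithms, duality, double shuffle relations.}

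\begin{document}

\begin{abstract}
We prove that every solution of the $\pp$-adic double shuffle relations for finite multiple zeta values comes from a unique solution of the classical double shuffle relations, and that the former satisfies Seki's $\pp$-adic duality if and only if the latter satisfies the classical duality. Modulo $\pp$, this proves the formal Kaneko--Zagier conjecture. We also extend Seki's duality for the finite star-multiple polylogarithms to a three-term relation.
\end{abstract}

\maketitle

\section{Introduction}

Seki \cite{S} proved a $\pp$-adic duality for the finite multiple zeta values (FMZVs) and for the finite star-multiple polylogarithms (FSMPs). We strengthen the first statement in Subsection \ref{ss:FMZV} and the second in Subsection \ref{ss:FSMP}. The principal result is Theorem \ref{main}. The result on polylogarithms, Theorem \ref{three}, is much more elementary.

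\subsection{Duality for FMZVs}\label{ss:FMZV}

Let $\HH=\Q\langle x,y\rangle$, $\HH^1=\Q+\HH y$ and $z_k=x^{k-1}y$. For an index $\kk=(k_1,\dots,k_m)$, put $z_\kk=z_{k_1}\cdots z_{k_m}$. If $z_\kk=wy$, then exchanging $x$ and $y$ in $w$ gives the word of the Hoffman dual $\kk^\vee$. We write $\sh$ for the shuffle product on $\HH$ and $*$ for the harmonic product on $\HH^1$.

Rosen's ring \cite{Ro} is $\Ah=\varprojlim_n\bigl(\prod_p\mathbb{Z}/p^n\mathbb{Z}\bigr)/\bigl(\bigoplus_p\mathbb{Z}/p^n\mathbb{Z}\bigr)$. It is complete with respect to $\pp=(p)_p$. The FMZV $\zeta_{\Ah}(\kk)$ is the class of the sums $\sum_{p>n_1>\dots>n_m\geq1}n_1^{-k_1}\cdots n_m^{-k_m}$, and $\zeta^\star_{\Ah}(\kk)$ is obtained by allowing equalities among the $n_i$. Seki lifted Hoffman's duality modulo $\pp$ \cite{Ho} to all orders.

\begin{theorem}[{\cite[Theorem 1.3]{S}}]\label{seki}
For every nonempty index $\kk$,
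\[
\sum_{i\geq0}\zeta^\star_{\Ah}(\{1\}^i,\kk)\pp^i=-\sum_{i\geq0}\zeta^\star_{\Ah}(\{1\}^i,\kk^\vee)\pp^i .
\]
\end{theorem}

The same formula holds for the $t$-adic symmetric multiple zeta values, and it has $q$-analogues; see \cite{TT,Is}. Jarossay \cite{J} related dualities of this kind to associators. We shall give a necessary and sufficient condition for the formula to hold for an arbitrary solution of the double shuffle relations.

Throughout, $R$ is a commutative $\Q$-algebra and $t\in R$ is an element such that $R=\varprojlim_nR/t^nR$. The case $t=0$ is allowed. Let $\rho$ be the anti-homomorphism for concatenation on $\HH^1$ given by
\[
\rho(z_k)=(-1)^k\sum_{l\geq0}\binom{k+l-1}{l}z_{k+l}\,t^l .
\]
A \emph{$t$-adic solution} is a linear map $Z\colon\HH^1\to R$ with $Z(1)=1$ and
\begin{equation}\label{DS}
Z(u*v)=Z(u)Z(v),\qquad Z(u\sh v)=Z(\rho(u)v)\qquad(u,v\in\HH^1).
\end{equation}
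Here and below, linear maps are applied termwise to series in $t$. The FMZVs form a solution with $(R,t)=(\Ah,\pp)$; see \cite{J,OSY}. For $t=0$, the relations \eqref{DS} are the finite double shuffle relations of Kaneko and Zagier \cite{KZ}. Let $Z^\star(\kk)$ be the sum of $Z(z_{\mathbf l})$ over all indices $\mathbf l$ obtained from $\kk$ by changing some (possibly none) of the commas into plus signs. We say that $Z$ satisfies the \emph{$t$-adic duality} if
\begin{equation}\label{D}
\sum_{i\geq0}\bigl(Z^\star(\{1\}^i,\kk)+Z^\star(\{1\}^i,\kk^\vee)\bigr)t^i=0\qquad\text{for all nonempty }\kk.
\end{equation}
For $t=0$, this is Hoffman's duality.

A \emph{classical solution} is a linear map $\Phi\colon\HH\to R$ satisfying the regularized double shuffle relations of multiple zeta values, with $\Phi(z_2)=0$ (Definition \ref{classical}). It is \emph{self-dual} if $\Phi(w^\dagger)=\Phi(w)$ for all words $w$, where $\dagger$ reverses a word and exchanges $x$ and $y$. This is the usual duality of multiple zeta values. The \emph{symmetrization} of $\Phi$ is
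\[
Z_\Phi(z_{k_1}\cdots z_{k_m})=\sum_{j=0}^m\Phi\bigl(\rho(z_{k_1}\cdots z_{k_j})\bigr)\,\Phi(z_{k_{j+1}}\cdots z_{k_m}).
\]

\begin{theorem}[The universal $\pp$-adic duality theorem]\label{main}
For every pair $(R,t)$ as above, the following hold.
\begin{enumerate}
\item The map $\Phi\mapsto Z_\Phi$ is a bijection from the classical solutions in $R$ onto the $t$-adic solutions in $R$.
\item $Z_\Phi$ satisfies the $t$-adic duality if and only if $\Phi$ is self-dual.
\end{enumerate}
\end{theorem}

Hoffman's duality is usually regarded as an analogue of the duality of multiple zeta values. By Theorem \ref{main}, in the presence of the double shuffle relations the two are equivalent, and the same is true of Seki's duality. No associator equation is assumed. Moreover, the lifting found by Seki always exists: every solution over a ring $R_0$ with $t=0$ which satisfies Hoffman's duality has a canonical lift to a $t$-adic solution over $R_0[[t]]$ which satisfies \eqref{D}.

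Let $\mathcal F$ be the algebra of formal FMZVs, that is, the universal target of a solution with $t=0$. Let $\mathcal Z$ be the algebra of formal multiple zeta values modulo $\zeta(2)$, that is, the universal target of a classical solution. Symmetrization defines a homomorphism $\mathcal F\to\mathcal Z$, which is surjective by the work of Yasuda \cite{Y}. Its injectivity is the \emph{formal Kaneko--Zagier conjecture} \cite[Conjecture 3.13]{BR}. Bachmann and Risan \cite{BR} proved the injectivity on the part of even weight and depth at most four. Related questions on adjoint double shuffle relations are studied in \cite{J,An}, and the $\pp$-adic Kaneko--Zagier conjecture is studied by means of confluence relations in \cite{S2}.

\begin{corollary}\label{KZ}
The map $\mathcal F\to\mathcal Z$ is an isomorphism. It carries the ideal generated by Hoffman's duality onto the ideal generated by the classical duality.
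\end{corollary}

\begin{corollary}\label{deduction}
The following statements are equivalent.
\begin{enumerate}
\item Every $t$-adic solution satisfies the $t$-adic duality.
\item Every solution with $t=0$ satisfies Hoffman's duality.
\item Every classical solution is self-dual.
\end{enumerate}
\end{corollary}

We do not prove that these three statements are true. The last one is the case $\zeta(2)=0$ of the long-standing problem of deducing the duality from the regularized double shuffle relations; see \cite[Section 7.2]{KM}.

\subsection{Duality for FSMPs}\label{ss:FSMP}

For a prime $p$ and indeterminates $\mathbf s=(s_1,\dots,s_r)$, put
\begin{gather*}
\Li^\star_p(\mathbf s)=\sum_{p>n_1\geq\dots\geq n_r\geq1}\frac{s_1^{n_1-n_2}\cdots s_{r-1}^{n_{r-1}-n_r}s_r^{n_r}}{n_1\cdots n_r},\\
\Lambda_p(\mathbf s)=\sum_{i\geq0}\Li^\star_p(\{1\}^i,\mathbf s)\,p^i .
\end{gather*}
Thus $\Lambda_p(\mathbf s)\in\mathbb Z_p[\mathbf s]$ has total degree less than $p$. Extending the results of Sakugawa and Seki \cite{SS} modulo $p^2$, Seki proved that
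\begin{equation}\label{sekiL}
\Lambda_p(\mathbf s)-\tfrac12\Lambda_p(s_1,\dots,s_{r-1},1)
\end{equation}
is invariant under $\mathbf s\mapsto1-\mathbf s$ in the adelic ring \cite[Theorem 3.2]{S}. His theorem for general indices \cite[Theorem 3.4]{S} follows by setting some variables equal to $0$ or $1$. Kawamura \cite{Ka} proved a symmetric analogue.

For further indeterminates $a,b,u$, write $s'=(s-a)/(b-a)$ and put
\[
\Lambda_p^{a,b}(\mathbf s;u)=(b-a)^p\bigl\{\Lambda_p(s_1',\dots,s_r')-\Lambda_p(s'_1,\dots,s'_{r-1},u')\bigr\}.
\]
This is a polynomial in all the variables, and it vanishes for $a=b$.

\begin{theorem}[The $p$-adic three-term relation]\label{three}
For every prime $p$ and every $r\geq1$, we have
\[
\Lambda_p^{a,b}(\mathbf s;u)+\Lambda_p^{b,c}(\mathbf s;u)=\Lambda_p^{a,c}(\mathbf s;u)\qquad\text{in }\mathbb Z_p[a,b,c,\mathbf s,u].
\]
\end{theorem}

For odd $p$, take $(a,b,c)=(0,1,0)$ and average over $u=0,1$. The result is the invariance of \eqref{sekiL}. For $r=1$ and $(a,b,u)=(0,1,0)$, the reduction modulo $p$ is a form of Kontsevich's four-term relation \cite{EG}.

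Section \ref{sec:notation} collects the algebraic tools. In Section \ref{sec:main} we prove Theorem \ref{three} and reduce Theorem \ref{main} to a linear statement, Theorem \ref{linear}. Section \ref{sec:proof} contains the proof of that statement.

\section{Notation and Definitions}\label{sec:notation}

\subsection{Words and series}

We identify a series $F\in R\langle\!\langle X,Y\rangle\!\rangle$ with the linear map $\HH\to R$ sending a word in $x,y$ to the coefficient of the corresponding word in $X,Y$. Let $A_k$ be the part of degree $k$ of $\Q\langle X,Y\rangle$, and let $L_k\subset A_k$ be the subspace of Lie polynomials. We use the standard facts on free Lie algebras in \cite{Reu}. Put
\[
z=x+y,\qquad\omega=yx-xy=yz-zy .
\]
We need three involutive algebra automorphisms, each given together with its transpose, so that $(\sigma F)(w)=F(\sigma w)$ and so on:
\begin{align*}
\sigma&\colon(x,y)\mapsto(-x,z),&(X,Y)&\mapsto(Y-X,Y),\\
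\theta&\colon(x,y)\mapsto(z,-y),&(X,Y)&\mapsto(X,X-Y),\\
\tau&\colon(x,y)\mapsto(-y,-x),&(X,Y)&\mapsto(-Y,-X).
\end{align*}
They satisfy $\tau=\sigma\theta\sigma$ and $\tau\sigma=\theta\tau$. Let $S$ be the anti-automorphism of $\HH$ with $Sx=-x$ and $Sy=-y$. For words $a,b$ and a letter $v$,
\begin{equation}\label{shid}
v(Sa\sh b)=\sum_{a=a'a''}Sa'\sh(a''vb).
\end{equation}
Indeed, removal of a given initial letter is a derivation for $\sh$, and applying it to the right-hand side gives a telescoping sum. A Lie series $G$ vanishes on shuffle products of nonempty words. Hence
\begin{equation}\label{lie}
G(avb)=G\bigl(v(Sa\sh b)\bigr),\qquad G\circ S=-G .
\end{equation}
A unital $\sh$-homomorphism $\Phi$ satisfies $\Phi^{-1}=\Phi\circ S$.

Put $Y_n=X^{n-1}Y$ and $Y_0=1$. The graded dual of $(\HH^1,*)$ is the cocommutative Hopf algebra
\[
\W=\Q\langle Y_1,Y_2,\dots\rangle,\qquad\Delta Y_n=\sum_{i+j=n}Y_i\otimes Y_j .
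\]
Let $\mathfrak p$ be its Lie algebra of primitive elements. The antipode of $(\HH^1,*)$ sends $z_{k_1}\cdots z_{k_m}$ to $(-1)^m$ times the sum of all contractions of $z_{k_m}\cdots z_{k_1}$ \cite{Ho}. In our notation it is $wy\mapsto-\sigma(Sw)y$. Therefore
\begin{equation}\label{anti}
P(wy)=P\bigl(\sigma(Sw)y\bigr)\qquad(P\in\mathfrak p,\ w\in\HH).
\end{equation}
We write $F_Y$ for the series obtained from $F$ by deleting the words which end in $X$.

\subsection{The double shuffle group}

\begin{definition}\label{classical}
A \emph{classical solution} in $R$ is a unital $\sh$-homomorphism $\Phi\colon\HH\to R$ such that $\Phi(x)=\Phi(y)=\Phi(xy)=0$ and
\[
\Phi_*=\Gamma(Y)\Phi_Y,\qquad\text{where}\quad\Gamma(Y)=\exp\sum_{n\geq2}\frac{(-1)^{n-1}}n\Phi(z_n)Y^n,
\]
is a $*$-homomorphism on $\HH^1$.
\end{definition}

These are the points of Racinet's scheme $\mathsf{DMR}_0$. Its coordinate ring is $\mathcal Z$, graded by weight; see \cite[Theorem 2]{IKZ} for the equivalent forms of the relations. We use two known facts.

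\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm(Racinet \cite[Th\'eor\`eme I]{Ra})} The classical solutions in any commutative $\Q$-algebra form a group under
\[
F\circledast G=F\cdot G(X,F^{-1}YF)=G(FXF^{-1},Y)\cdot F .
\]
\item {\rm(Euler's formula; see \cite{IKZ}, \cite[Section 2]{BR})} Every classical solution satisfies $\Phi(z_n)=0$ for even $n$.
\end{enumerate}
\end{theorem}

For a connected graded commutative $\Q$-algebra $B$ with finite-dimensional graded pieces, the \emph{tangent space} in weight $k\geq1$ is the space of linear forms on $B_k$ which vanish on products of elements of positive weight.

\begin{lemma}\label{free}
Let $C$ be the coordinate ring of a subgroup scheme of $\mathsf{DMR}_0$ defined by a homogeneous ideal. A graded homomorphism $B\to C$ which is bijective on all tangent spaces is an isomorphism.
\end{lemma}

\begin{proof}
The ring $C$ is a connected graded commutative Hopf algebra over $\Q$. By the Hopf--Leray theorem \cite[Section 7]{MM}, it is a polynomial ring on homogeneous generators. The homomorphism is bijective on indecomposables, and hence surjective. Homogeneous lifts of the generators of $C$ generate $B$ and are algebraically independent.
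\end{proof}

The tangent space $\mathfrak d_k$ of $\mathcal Z$ is zero for $k\leq2$. For $k\geq3$, it is
\[
\mathfrak d_k=\Bigl\{\varphi\in L_k\Bigm|\varphi_Y+\frac{(-1)^{k-1}}k\varphi(z_k)Y^k\in\mathfrak p\Bigr\}.
\]
A classical solution is self-dual exactly when it is fixed by $F\mapsto F^\dagger=\tau(F)^{-1}$. The two formulas for $\circledast$ give $(F\circledast G)^\dagger=F^\dagger\circledast G^\dagger$. So the self-dual solutions form a subgroup scheme as in Lemma \ref{free}. We denote its coordinate ring by $\mathcal Z^\dagger$. Its tangent spaces are $\{\varphi\in\mathfrak d_k\mid\tau\varphi=-\varphi\}$.

\section{The three-term relation and the universal duality theorem}\label{sec:main}

\subsection{The three-term relation for FSMPs}

The translation formula in the following proof is a homogeneous form of \cite[Theorem 2.5]{SS}, and the product evaluation is that of \cite[Lemma 4.1]{S}.

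\begin{proof}[Proof of Theorem \ref{three}]
Put $U_0=0$ and
\[
U_n(\mathbf s;u)=\sum_{n=n_1\geq\dots\geq n_r\geq1}\frac{s_1^{n_1-n_2}\cdots s_{r-1}^{n_{r-1}-n_r}(s_r^{n_r}-u^{n_r})}{n_2\cdots n_r}.
\]
This polynomial is homogeneous of degree $n$. Let $\nabla=\partial_u+\sum_i\partial_{s_i}$. We claim that $\nabla U_n=nU_{n-1}$. This is clear for $r=1$. For $r>1$, write $U_n=\sum_{m=1}^ns_1^{n-m}V_m/m$ with $V_m=U_m(s_2,\dots,s_r;u)$. By induction on $r$,
\[
\nabla U_n=\sum_{m=1}^{n-1}\Bigl(\frac{n-m}m+1\Bigr)s_1^{n-1-m}V_m=nU_{n-1}.
\]
Taylor's formula now gives
\[
U_p(\mathbf s-1;u-1)-U_p(\mathbf s;u)=\sum_{n=1}^{p-1}(-1)^{p-n}\binom pnU_n(\mathbf s;u).
\]
The right-hand side equals $p\Lambda_p^{0,1}(\mathbf s;u)$, because
\[
\sum_{i\geq0}\ \sum_{p>m_1\geq\dots\geq m_i\geq n}\frac{p^i}{m_1\cdots m_i}=\prod_{m=n}^{p-1}\frac m{m-p}=(-1)^{p-n}\frac np\binom pn .
\]
By homogeneity, $p\Lambda_p^{a,b}(\mathbf s;u)=U_p(\mathbf s-b;u-b)-U_p(\mathbf s-a;u-a)$. The theorem follows.
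\end{proof}

\subsection{Symmetrization}

Put $\xi=\sum_{n\geq0}t^nx^n$. From the definition of $\rho$,
\begin{equation}\label{rho}
\rho(wy)=-(\xi\sh Sw)\,y\qquad(w\in\HH).
\end{equation}
The next proposition is essentially known \cite{J,OSY,BR}. We prove it in our conventions.

\begin{proposition}\label{sym}
Let $\Phi$ be a classical solution and $G=\Phi^{-1}Y\Phi$. Then $Z_\Phi(v)=G(\xi yv)$ for all $v\in\HH^1$, and $Z_\Phi$ is a $t$-adic solution.
\end{proposition}

\begin{proof}
The series $\Phi^{-1}$ is a $\sh$-homomorphism which vanishes on $x^n$ for $n>0$. Hence $\Phi^{-1}(\xi)=1$, and \eqref{shid} and \eqref{rho} give
\[
\Phi^{-1}(\xi yw)=\Phi^{-1}\bigl(y(S\xi\sh w)\bigr)=\Phi(\rho(wy)).
\]
Summing over the position in $\xi yv$ of the middle letter $Y$ of $G$, we get the first assertion.

The series $G$ is a Lie series. For $u=wy$ we have
\[
S\bigl(-\xi y(\xi\sh Sw)\bigr)=(S\xi\sh w)\,y\,S\xi=S\xi\sh u .
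\]
Applying \eqref{lie} twice, we obtain
\[
G(\xi y\rho(u)v)=G\bigl(y(S\xi\sh u\sh v)\bigr)=G\bigl(\xi y(u\sh v)\bigr).
\]
This is the shuffle relation.

As a series in the $Y_n$, we have $Z_\Phi=(\Phi_Y\circ\rho)\Phi_Y$. Also $\Phi_*\circ\rho=(\Phi_Y\circ\rho)\Gamma(-Y)$, and $\Gamma(-Y)\Gamma(Y)=1$ by Theorem \ref{known}(2). Thus $Z_\Phi=(\Phi_*\circ\rho)\Phi_*$. The map $\rho$ respects $*$, since it is the reversal combined with the substitution $n^{-k}\mapsto(t-n)^{-k}$, which is multiplicative in $n^{-k}$. So $Z_\Phi$ is a product of two group-like series for $\Delta$, and hence a $*$-homomorphism.
\end{proof}

The identity \eqref{ren} below is a theorem of Ren \cite{Ren}, who deduced it from the two antipodes. See \cite{EF,KM} for closely related results at the level of groups.

\begin{lemma}\label{special}
Every $\varphi\in\mathfrak d_k$ satisfies
\begin{equation}\label{ren}
[\varphi,X]+\sigma[\varphi,X]=0,
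\end{equation}
and every classical solution satisfies $\Phi X\Phi^{-1}+\sigma(\Phi X\Phi^{-1})=Y$.
\end{lemma}

\begin{proof}
The correction term in the definition of $\mathfrak d_k$ vanishes for even $k$ by Theorem \ref{known}(2), and it satisfies \eqref{anti} for odd $k$. Hence \eqref{anti} and \eqref{lie} give
\[
\varphi(wy)=\varphi(\sigma(Sw)y)=\varphi(y\,\sigma w).
\]
The value of the left-hand side of \eqref{ren} at $ywz$ is therefore $\varphi(yw)-\varphi(\sigma(w)y)=0$. Regard $\HH$ as the free algebra on the letters $y<z$. Every Lyndon word of length at least two has the form $ywz$. A Lie polynomial vanishing on all Lyndon words is zero, so \eqref{ren} holds.

Let $\alpha_\Phi$ be the automorphism $(X,Y)\mapsto(\Phi X\Phi^{-1},Y)$. The second assertion says that $\alpha_\Phi$ commutes with $\sigma$. Since $\alpha_{F\circledast G}=\alpha_F\alpha_G$, this condition defines a subgroup scheme with homogeneous ideal. By \eqref{ren} it has the same tangent spaces as $\mathsf{DMR}_0$, so it is the whole group by Lemma \ref{free}.
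\end{proof}

\begin{proposition}\label{easy}
If $\Phi$ is self-dual, then $Z_\Phi$ satisfies the $t$-adic duality.
\end{proposition}

\begin{proof}
Apply $\tau$ to the second identity of Lemma \ref{special}. Since $\tau\Phi=\Phi^{-1}$ and $\tau\sigma=\theta\tau$, we get $G+\theta G=X$ for $G=\Phi^{-1}Y\Phi$.

Write $z_\kk=w_0y$, and let $w$ be the result of substituting $z$ for $y$ in $w_0$. Since $\theta$ exchanges $x$ and $z$, any linear map $Z$ satisfies
\begin{equation}\label{star}
Z^\star(\{1\}^i,\kk)=Z(z^iwy),\qquad Z^\star(\{1\}^i,\kk^\vee)=Z(z^i\theta(w)y).
\end{equation}
The series
\[
q=(1-tx)^{-1}y(1-tz)^{-1}=\sum_{n\geq1}(z^n-x^n)t^{n-1}
\]
satisfies $\theta q=-q$. By Proposition \ref{sym}, the left-hand side of \eqref{D} is
\[
G(qwy)+G(q\,\theta(w)y)=(G+\theta G)(qwy)=X(qwy)=0.\qedhere
\]
\end{proof}

\subsection{The universal duality theorem for FMZVs}

Let $\mathfrak f_k$ be the tangent space of $\mathcal F$ in weight $k$. It consists of the elements $f\in\mathfrak p$ of weight $k$ which satisfy the second relation in \eqref{DS} with $t=0$. By Proposition \ref{sym}, the tangent map of $\mathcal F\to\mathcal Z$ is
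\[
\mathfrak d_k\longrightarrow\mathfrak f_k,\qquad\varphi\longmapsto f_\varphi,\qquad f_\varphi(wy)=\varphi(wy)-\varphi(yw).
\]

\begin{theorem}\label{linear}
This map is bijective for every $k\geq1$. If $f_\varphi$ satisfies Hoffman's duality, then $\tau\varphi=-\varphi$.
\end{theorem}

We postpone the proof to Section \ref{sec:proof}. For $n\geq1$, let $\mathcal F_n$ be the quotient of $(\HH^1,*)\otimes\Q[t]/(t^n)$ by the ideal generated by all $u\sh v-\rho(u)v$. Let $\mathcal F_n^\vee$ be its quotient by the relations \eqref{D}. Thus $\mathcal F_1=\mathcal F$.

\begin{theorem}\label{iso}
For every $n\geq1$, symmetrization induces isomorphisms
\[
\mathcal F_n\simeq\mathcal Z[t]/(t^n),\qquad\mathcal F_n^\vee\simeq\mathcal Z^\dagger[t]/(t^n).
\]
\end{theorem}

\begin{proof}
The homomorphisms exist by Propositions \ref{sym} and \ref{easy}. For $n=1$, both are bijective on tangent spaces by Theorem \ref{linear}, so both are isomorphisms by Lemma \ref{free}. For general $n$, they are isomorphisms modulo the nilpotent element $t$, and hence surjective. The targets are free over $\Q[t]/(t^n)$. So in each case the kernel $K$ satisfies $K/tK=0$, and $K=0$.
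\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and its corollaries]
A $t$-adic solution in $R$ is a compatible family of $\Q[t]$-algebra homomorphisms $\mathcal F_n\to R/t^nR$. By Theorem \ref{iso}, this is the same as a compatible family of $\Q$-algebra homomorphisms $\mathcal Z\to R/t^nR$, that is, a classical solution in $R$. The first family factors through the algebras $\mathcal F_n^\vee$ if and only if the second factors through $\mathcal Z^\dagger$. This proves Theorem \ref{main}, and Corollary \ref{deduction} is immediate from it. Corollary \ref{KZ} is the case $n=1$ of Theorem \ref{iso}.
\end{proof}

\section{Proof of Theorem \ref{linear}}\label{sec:proof}

We have $\mathfrak d_1=\mathfrak f_1=0$, so let $k\geq2$. We first show that an element of $\mathfrak f_k$ is a contraction of a cyclically invariant polynomial. We then transfer the harmonic relations to that polynomial.

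\subsection{The shuffle relation over the projective line}

In this subsection we extend scalars to $\mathbb C$. This is harmless, since Proposition \ref{tree} concerns linear conditions defined over $\Q$.

For a nonzero $v=\alpha x+\beta y$, let $\mathcal S_v$ be the space of $h\in A_{k-1}$ such that
\begin{equation}\label{Sv}
h\circ S=-h,\qquad h\bigl(av\sh b+a\sh bv+S(a)vb\bigr)=0\quad(a,b\in\HH).
\end{equation}
Since $av\sh bv=(av\sh b+a\sh bv)v$, the polynomial $hY$ satisfies the second relation in \eqref{DS} with $t=0$ exactly when $h\in\mathcal S_y$. The key observation is that \eqref{Sv} is \emph{linear in $v$}. Consequently
\begin{equation}\label{two}
\mathcal S_y\cap\mathcal S_z=\bigcap_{v\neq0}\mathcal S_v .
\end{equation}

Define $\pi_v\colon L_{k+1}\to A_{k-1}$ by $(\pi_vg)(w)=g(vwv)$. The description of its image below is a dual form of \cite[Proposition 12]{KZ}.

\begin{lemma}\label{fibre}
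The image of $\pi_v$ is $\mathcal S_v$, and its kernel is $[\beta X-\alpha Y,L_k]$.
\end{lemma}

\begin{proof}
After a linear change of letters we may assume $v=y$. Then everything is graded by the degree in $Y$. For $g\in L_{k+1}$, \eqref{lie} gives
\[
g(yS(w)y)=-g(ywy),\qquad g(yS(a)yby)=-g\bigl(y(ay\sh by)\bigr).
\]
So the image lies in $\mathcal S_y$.

Let $\lambda$ be the linear map sending a word $E_1E_2\cdots E_m$ in $X,Y$ to the Lie polynomial $[\cdots[E_1,E_2],\dots,E_m]$. Expanding the brackets, we find that for every polynomial $P$ and every word $c$,
\begin{equation}\label{dynkin}
\lambda(YP)(c)=\sum_{c=ayb}P(Sa\sh b).
\end{equation}
Let $h\in\mathcal S_y$ have degree $d$ in $Y$. Take $P=hY$ and $c=ywy$. By \eqref{Sv}, every term on the right-hand side equals $h(w)$. Hence $\pi_y\lambda(YhY)=(d+2)h$, and the image is all of $\mathcal S_y$.

Let $g\in\ker\pi_y$ have degree $d$ in $Y$; we may assume $d\geq1$. Define $P$ by $P(w)=g(yw)$. By \eqref{lie} and \eqref{dynkin}, $\lambda(YP)=dg$. Since $\pi_yg=0$, we can write $P=P'X$. Thus $dg=[\lambda(YP'),X]\in[X,L_k]$. The opposite inclusion is clear.
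\end{proof}

Call $H\in A_{k+1}$ \emph{cyclic} if $H(ab)=H(ba)$ for all words $a,b$, and put $(cH)(w)=H(\omega w)$. If $H$ is cyclic and $cH=0$, then $H$ vanishes on the two-sided ideal generated by $\omega$. So $H$ is \emph{symmetric}: its value at a word does not depend on the order of the letters.

Let $\mathcal T$ be the space of cyclic $H\in A_{k+1}$ for which $w\mapsto H(vw)$ belongs to $L_k$ for every $v$. Writing $H=X\phi_1+Y\phi_2$, we identify it with the familiar space of special derivations:
\begin{equation}\label{T}
\mathcal T\simeq\{(\phi_1,\phi_2)\in L_k^2\mid[X,\phi_1]+[Y,\phi_2]=0\}.
\end{equation}

\begin{proposition}\label{tree}
The map $c$ is an isomorphism from $\mathcal T$ onto $\mathcal S_y\cap\mathcal S_z$.
\end{proposition}

\begin{proof}
A symmetric Lie polynomial of degree at least two is zero, so $c$ is injective on $\mathcal T$. Let $H\in\mathcal T$ and $v\neq0$. Choose $v'$ with $\omega=vv'-v'v$ and $E\in A_1$ with $E(v)=1$. Define $\phi\in L_k$ by $\phi(w)=H(v'w)$. Then
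\[
(cH)(w)=\phi(wv)-\phi(vw)=(\pi_v[E,\phi])(w),
\]
so $cH\in\mathcal S_v$. It remains to compare dimensions.

On the projective line with coordinates $(\alpha:\beta)$, consider the complex of vector bundles
\[
0\longrightarrow L_k\otimes\mathcal O(-3)\xrightarrow{\ \ad(\beta X-\alpha Y)\ }L_{k+1}\otimes\mathcal O(-2)\xrightarrow{\ \pi_v\ }A_{k-1}\otimes\mathcal O .
\]
The first map is injective on each fibre because $k\geq2$. By Lemma \ref{fibre}, the complex is exact on each fibre. So the image of $\pi_v$ is a subbundle $\mathcal E$ of the trivial bundle, with fibres $\mathcal S_v$. By \eqref{two}, $H^0(\mathcal E)=\mathcal S_y\cap\mathcal S_z$. As $H^0(\mathcal O(-2))=0$, the long exact sequence gives
\[
H^0(\mathcal E)\simeq\ker\bigl(L_k\otimes H^1(\mathcal O(-3))\longrightarrow L_{k+1}\otimes H^1(\mathcal O(-2))\bigr).
\]
Take the \v{C}ech bases $\alpha^{-1}\beta^{-2}$, $-\alpha^{-2}\beta^{-1}$ of $H^1(\mathcal O(-3))$ and $\alpha^{-1}\beta^{-1}$ of $H^1(\mathcal O(-2))$. In these bases the last map is $(\phi_1,\phi_2)\mapsto[X,\phi_1]+[Y,\phi_2]$. By \eqref{T}, its kernel has the same dimension as $\mathcal T$.
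\end{proof}

\subsection{The harmonic relation on cyclic polynomials}

Since $\W$ is the enveloping algebra of $\mathfrak p$, the Poincar\'e--Birkhoff--Witt theorem gives
\[
\W=\bigoplus_{m\geq0}\W^{(m)},\qquad\W^{(m)}=\operatorname{span}\{P^m\mid P\in\mathfrak p\}.
\]
Each summand is graded by weight and is stable under every derivation of $\W$ which preserves $\mathfrak p$, in particular under $\ad\mathfrak p$. Define the cyclic derivatives $\partial_n$ and two operators $\partial'$, $\partial''$ on $\W$ by
\begin{gather*}
\partial_n(Y_{n_1}\cdots Y_{n_r})=\sum_{i:\,n_i=n}Y_{n_{i+1}}\cdots Y_{n_r}Y_{n_1}\cdots Y_{n_{i-1}},\\
\partial'F=\sum_{n\geq1}Y_{n-1}\,\partial_nF,\qquad\partial''F=\sum_{n\geq1}(\partial_nF)\,Y_{n-1}.
\end{gather*}

\begin{lemma}\label{PBW}
The operators $\partial'$ and $\partial''$ map $\W^{(m+1)}$ into $\W^{(m)}$.
\end{lemma}

\begin{proof}
Adjoin to $\W$ a free primitive generator $\varepsilon$, and write $\equiv$ for congruence modulo the span of commutators. An element $U\in\W$ is determined by the class of $\varepsilon U$. Let $\delta$ be the derivation from $\W$ to the enlarged algebra with $\delta Y_n=\varepsilon Y_{n-1}$ for $n\geq1$. Then $\delta F\equiv\varepsilon\,\partial'F$.

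The identity $\Delta\delta=(\delta\otimes1+1\otimes\delta)\Delta$ holds on the generators, and hence on $\W$. So, for $P\in\mathfrak p$, the element $\delta P$ is primitive. It therefore lies in the Lie algebra generated by $\mathfrak p$ and $\varepsilon$. Being linear in $\varepsilon$, it is a linear combination of elements $\ad Q_1\cdots\ad Q_j(\varepsilon)$ with $j\geq0$ and $Q_i\in\mathfrak p$. Now $\delta(P^{m+1})\equiv(m+1)\delta(P)P^m$ and
\[
\bigl(\ad Q_1\cdots\ad Q_j(\varepsilon)\bigr)P^m\equiv(-1)^j\,\varepsilon\,\ad Q_j\cdots\ad Q_1(P^m).
\]
Hence $\partial'(P^{m+1})\in\W^{(m)}$. For $\partial''$, use $\delta Y_n=Y_{n-1}\varepsilon$ instead.
\end{proof}

Let $N$ send a word of length $l\geq1$ in $X,Y$ to the sum of its $l$ cyclic rotations. On the part of $\W$ of positive weight, the kernel of $N$ is the span of commutators. Since $\mathfrak p$ generates $\W$, this kernel is
\begin{equation}\label{kerN}
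[\mathfrak p,\W]=\bigoplus_m[\mathfrak p,\W^{(m)}].
\end{equation}
For $F\in\W$ of weight $k+1$, we have $(NF)_Y=\sum_nY_n\partial_nF=\sum_n(\partial_nF)Y_n$. Deleting the first letter in the first expression, and the second last letter in the second, we obtain
\begin{equation}\label{partial}
(\partial'F)(wy)=(NF)(zwy),\qquad(\partial''F)(wy)=(NF)(wzy).
\end{equation}
As $NF$ is cyclic, it follows that
\begin{equation}\label{diff}
(\partial'-\partial'')F=c(NF)\,Y .
\end{equation}

\begin{proposition}\label{harm}
Let $H\in\mathcal T$ and define $\varphi\in L_k$ by $\varphi(w)=H(zw)$. If $(cH)Y\in\mathfrak p$, then $\varphi\in\mathfrak d_k$.
\end{proposition}

\begin{proof}
For $k=2$ we have $\mathcal T=0$ by \eqref{T}, so let $k\geq3$. Since $H$ is cyclic and $H(x^{k+1})=0$, we can write $H=NF$ with $F\in\W$ of weight $k+1$. Decompose $F=\sum_{m\geq1}F_m$ with $F_m\in\W^{(m)}$, and put $H_m=NF_m$. By assumption and \eqref{diff}, $(\partial'-\partial'')F\in\W^{(1)}$. Lemma \ref{PBW} shows that $cH_m=0$ for $m\neq2$. So $H_m$ is symmetric for $m\neq2$.

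Let $d$ be the derivation with $dX=1$ and $dY=0$. It is the transpose of $w\mapsto x\sh w$, so it annihilates $L_k$. On $\W$ it is given by $dY_n=(n-1)Y_{n-1}$, and one checks on the generators that $\Delta d=(d\otimes1+1\otimes d)\Delta$. Hence $d$ preserves $\mathfrak p$ and each $\W^{(m)}$. For $U\in A_{k+1}$, we have
\begin{equation}\label{dN}
(NdU)(w)=(dNU)(w)-(NU)(xw).
\end{equation}
Indeed, mark one letter $X$ of a word and delete it from all $k+1$ rotations. This produces the $k$ rotations of the shorter word, and the rotation starting just after the marked letter is produced twice.

Write $H=X\phi_1+Y\phi_2$ with $\phi_i\in L_k$. Then $dH=\phi_1$, so $NdF=0$ by \eqref{dN}. By \eqref{kerN}, $NdF_m=0$ for every $m$. For $m\neq2$, the symmetry of $H_m$ and \eqref{dN} give
\[
0=H_m(x\sh w)-H_m(xw)=k\,H_m(xw)
\]
for all words $w$ of length $k$. So $H_m$ is a multiple of $Y^{k+1}$.

We have shown that $H=NF_2+\gamma Y^{k+1}$ for a scalar $\gamma$. By \eqref{partial} and Lemma \ref{PBW},
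\[
\varphi_Y-\gamma Y^k=\partial'F_2\in\mathfrak p .
\]
By Newton's identities, $y^k$ is congruent to $\frac{(-1)^{k-1}}kz_k$ modulo harmonic products of nonempty words. Since $\varphi(y^k)=0$, we get $-\gamma=\frac{(-1)^{k-1}}k\varphi(z_k)$. Thus $\varphi\in\mathfrak d_k$.
\end{proof}

\subsection{End of the proof}

Let $H\in\mathcal T$ and $\varphi(w)=H(zw)$. Since $H$ is cyclic and $\omega=yz-zy$,
\begin{equation}\label{last}
(cH)(w)=\varphi(wy)-\varphi(yw).
\end{equation}

\emph{Surjectivity.} Let $f=hY\in\mathfrak f_k$. Then $h\in\mathcal S_y$. By \eqref{anti} and $h\circ S=-h$, we have $\sigma h=-h$. The map $\sigma$ respects $\sh$, commutes with $S$ and sends $y$ to $z$. Hence $h\in\mathcal S_z$ as well. By Proposition \ref{tree}, $h=cH$ for some $H\in\mathcal T$. By Proposition \ref{harm}, the corresponding $\varphi$ lies in $\mathfrak d_k$, and $f=f_\varphi$ by \eqref{last}.

\emph{Injectivity.} Let $\varphi\in\mathfrak d_k$. By \eqref{ren},
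\[
H:=X\varphi+(Y-X)\,\sigma(\varphi)=\varphi X+\sigma(\varphi)\,(Y-X).
\]
These two expressions show that $H\in\mathcal T$, that $\sigma H=H$, and that $H(zw)=\varphi(w)$. By \eqref{last}, $f_\varphi=(cH)Y$. If $f_\varphi=0$, then $H=0$ by Proposition \ref{tree}, and so $\varphi=0$.

\emph{Duality.} Keep this $H$, and suppose that $f_\varphi$ satisfies Hoffman's duality. By \eqref{star}, this means that $\theta(cH)=-cH$. Since $\theta\omega=-\omega$, we get $c(\theta H)=cH$. The space $\mathcal T$ is stable under $\theta$, so $\theta H=H$ by Proposition \ref{tree}. Then $H$ is also fixed by $\tau=\sigma\theta\sigma$. Finally, $\tau z=-z$ gives
\[
\varphi(\tau w)=H(z\,\tau w)=-H(\tau(zw))=-\varphi(w).
\]
This proves Theorem \ref{linear}.\qed

\end{document}
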